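\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bH}{\mathbf H}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
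\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Ordinarity of almost all Kummer twists on very affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(X\) be a smooth closed subvariety of \(\Gm^d\) over a number field, stable under no nontrivial
translation. We prove that, modulo a large prime \(p\) of degree one, the Newton polygon of the
\(L\)-function of \(X\) twisted by a character of \((\bbF_p^\times)^d\) equals its Hodge polygon for
all but \(o(p^d)\) characters. For almost all characters, the character sum itself has the least
valuation that the Hodge polygon allows.

No genericity or monodromy hypothesis is imposed on \(X\), and the estimates are uniform in families.
They extend Stickelberger's theorem on Jacobi sums over prime fields to varieties of any dimension.
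\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let \(p\) be a prime, let \(X\subseteq\Gm^d\) be a smooth closed subvariety of dimension \(n\) over
\(\bbF_p\), and let \(\omega\colon\bbF_p^\times\to\bbZ_p^\times\) be the Teichm\"uller character. Every
character of \(\Gm^d(\bbF_p)\) has the form \(\chi_\mu(x)=\prod_i\omega(x_i)^{\mu_i}\) for a unique
\(\mu\in\{0,\dots,p-2\}^d\). It gives rise to the sums and the \(L\)-function
\[
 S_m(X,\chi_\mu)=\sum_{x\in X(\bbF_{p^m})}\chi_\mu(\mathrm N_{\bbF_{p^m}/\bbF_p}x),
 \qquad
 L(X,\chi_\mu;Y)=\exp\sum_{m\ge1}S_m(X,\chi_\mu)\frac{Y^m}{m}.
\]
The distribution of the sums in \(\bbC\), as the character varies, is the subject of the theories of
Katz \cite{Katz12} and Forey--Fres\'an--Kowalski \cite{FFK}. The \(p\)-adic counterpart asks for the
valuations of the sums and of the reciprocal roots of the \(L\)-function. For the line
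\(x_1+x_2=1\), Stickelberger's theorem \cite{St} gives the answer. The Jacobi sum is a unit if
\(\mu_1+\mu_2>p-1\), and has valuation one if \(\mu_1,\mu_2>0\) and \(\mu_1+\mu_2<p-1\). For other
varieties the known results are of three kinds.

\begin{enumerate}[(a)]
\item The Newton polygon lies above a Hodge polygon, as in Mazur's theorem \cite{Mazur}.
Adolphson--Sperber proved this for complements of transversal hypersurfaces in projective space
\cite[Th.~4.7]{AS}. Kramer-Miller proved it on curves, and asked for the Newton polygon of a generic
character \cite[\S1.3]{KM}.

\item Equality, called \emph{ordinarity}, is known for the generic member of various families. We
mention Illusie on complete intersections \cite{Ill}, Bouw on cyclic covers \cite{Bouw}, and Zhu on a
hyperelliptic pencil \cite{Zhu}. These results say nothing about a prescribed member. For a fixed
variety and a fixed character, ordinarity at infinitely many primes is an instance of the conjecture
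attributed to Serre, which is open even for abelian varieties (see \cite{MS,Sawin}).

\item On a fixed curve in a fixed characteristic, Raynaud showed that Frobenius is bijective on
\(H^1\) of a general line bundle of degree zero \cite{Ray}. Tamagawa extended this to certain
tamely ramified characters \cite{Tam}.
\end{enumerate}

Here the variety is prescribed and has any dimension, and only the character is generic. The
characters of \(\Gm^d(\bbF_p)\) are not parametrized by a variety, so semicontinuity of Newton
polygons does not apply, and ``generic'' has to be understood as ``almost all''. In this sense we
determine the generic Newton polygon.

\subsection{Statements}

\subsubsection{Hodge numbers}

Let \(R\) be a finitely generated ring, and let \(X\subseteq\mathbb G_{m,R}^d\) be a closed subscheme,
smooth over \(R\), with geometrically connected fibres of dimension \(n\ge1\). Suppose that
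\(X=\bar X\setminus D\), where \(\bar X\) is smooth and projective over \(R\) and \(D\) is a relative
simple normal crossings divisor. By resolution of singularities and spreading out, every smooth
geometrically connected closed subvariety of positive dimension of a split torus over a number field
has such a model. We assume throughout:
\begin{itemize}
\item[\((*)\)] no geometric fibre of \(X\) in characteristic zero is stable under translation by an
element \(\ne1\) of the torus.
\end{itemize}

Given a homomorphism \(R\to\bbF_p\), write \(X_p\), \(\bar X_p\) for the fibres. For \(s\in\bbR^d\), put
\[
 L_s=\cO_{\bar X_p}\Bigl(\Bigl\lfloor\sum_is_i\operatorname{div}(x_i)\Bigr\rfloor\Bigr),
 \qquad
 h^i(s)=\dim H^{n-i}\bigl(\bar X_p,\Omega^i(\log D)\otimes L_s\bigr).
\]
These numbers are locally constant off a locally finite union of rational hyperplanes. The
\emph{Hodge polygon} of \(\chi_\mu\) has slope \(i\) with multiplicity \(h^i(\mu/(p-1))\). Valuations are
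normalized by \(v_p(p)=1\).

\subsubsection{Valuations}

\begin{thm}[almost all twists are ordinary]\label{thm:newton}
For every \(\varepsilon>0\) there is an integer \(p_0\) with the following property. For every prime
\(p\ge p_0\), every homomorphism \(R\to\bbF_p\), and all but at most \(\varepsilon p^d\) characters
\(\chi_\mu\), the function \(L(X_p,\chi_\mu;Y)^{(-1)^{n+1}}\) is a polynomial whose Newton polygon is
the Hodge polygon of \(\chi_\mu\).
\end{thm}

If the first slope is multiple, the Newton polygon does not determine the valuation of the sum. The
next result shows that cancellation among the dominant roots is also rare.

\begin{thm}[valuation of the sum]\label{thm:sum}
For every \(\varepsilon>0\) there is an integer \(p_0\) such that, for every prime \(p\ge p_0\), every
homomorphism \(R\to\bbF_p\), and all but at most \(\varepsilon p^d\) characters \(\chi_\mu\),
\[
 v_p\bigl(S_1(X_p,\chi_\mu)\bigr)=\min\bigl\{i: h^i(\mu/(p-1))\ne0\bigr\}.
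\]
\end{thm}

Applied to lines, Theorem~\ref{thm:newton} concerns Dirichlet \(L\)-functions.

\begin{cor}\label{cor:dirichlet}
Let \(d\ge2\) and \(\varepsilon>0\), and let \(p\) be large in terms of \(d\) and \(\varepsilon\). Let
\(\lambda_1,\dots,\lambda_d\in\bbF_p\) be any distinct elements. For all but at most
\(\varepsilon p^d\) of the Dirichlet characters \(P\mapsto\prod_i\omega(P(\lambda_i))^{\mu_i}\) of
\(\bbF_p[z]\), the \(L\)-function has exactly
\[
 \Bigl\lfloor\frac{\mu_1+\dots+\mu_d}{p-1}\Bigr\rfloor
\]
reciprocal roots of valuation zero, and its other reciprocal roots have valuation one.
\end{cor}

\begin{rem}
Condition \((*)\) cannot be dropped. On the curve \(x_1^2+x_2=1\), the sum \(S_1\) vanishes whenever
\(\mu_1\) is odd, so the two reciprocal roots have the same valuation. On the other hand
\(h^0(s)=h^1(s)=1\) on the part of \((0,1)^2\) where \(1<s_1+2s_2<2\). Both theorems fail for this curve.
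\end{rem}

\begin{rem}
We treat only prime fields, and we obtain no power saving in the number of exceptional characters.
The theorems say nothing about a character of fixed order as \(p\) varies, so they do not imply
Serre's conjecture for any variety.
\end{rem}

\subsection{Outline of the proofs}

The twist by \(\chi_\mu\) is ordinary when the Hodge and conjugate filtrations are opposite on a
twisted de Rham cohomology group modulo \(p\). The groups for neighbouring \(\mu\) are identified by
multiplication by monomials. This identification preserves the conjugate filtration and moves the
Hodge filtration. The Hasse invariants therefore satisfy linear recurrences of bounded order. We
show that they cannot vanish along a long arithmetic progression, and conclude by Szemer\'edi's
theorem. That theorem is applied to recurrences in the same way by B\'ezivin \cite{Bez}.

The difficulty is that a Hasse invariant might be the zero solution of its recurrence. It is the
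pairing of a Hodge line with a functional on an exterior power of the cohomology. The exterior power
may be reducible as a difference module, and the functional might vanish on the summand generated by
the line.

To exclude this we let the exponent run over a projective line with coordinate \(t\). At
\(t=\infty\) the cohomology splits into lines indexed by the critical points of a monomial \(g\) on
\(X\). In characteristic zero, the critical values give a regular element of the difference Galois
group, and the Hodge filtration degenerates under a maximal torus to a coordinate flag
(Proposition~\ref{prop:projector}). This use of critical points to produce a torus is in the spirit
of Kr\"amer's work on Gauss maps \cite{Kr}.

In characteristic \(p\), the \(p\)-th power of the shift operator splits the cohomology by critical
points over the whole field \(\bar\bbF_p(t)\). A splitting of this kind, coming from \(p\)-curvature,
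was obtained for the Knizhnik--Zamolodchikov equations by Varchenko--Vologodsky \cite{VV}. We show
that the limit at a point of \(\bbF_p\) of a suitable sum of these lines is a step of the conjugate
filtration (Lemma~\ref{lem:limit}), by adapting the proof of Mazur's theorem given by Berthelot--Ogus
\cite[\S8]{BO}. Information at \(t=\infty\) is thus carried to the characters of \(\bbF_p^\times\).

In \S\ref{sec:prelim} we set up the twisted de Rham complexes and their Frobenius.
Section~\ref{sec:zero} treats the difference module in characteristic zero, and \S\ref{sec:modp} its
reduction modulo \(p\). The results above are proved in \S\ref{sec:proofs}, and
Lemma~\ref{lem:limit} in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Reductions and alcoves}

Fix \(\varepsilon\). By noetherian induction on \(\Spec R\), it suffices to prove the theorems when
\(R\) is a domain, and we may \emph{shrink} \(R\), that is, invert a nonzero element. In positive
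characteristic there is nothing to prove. We therefore assume that \(R\) is a domain smooth over
\(\bbZ\), so that every \(\bbF_p\)-point lifts to \(\bbZ_p\). Let \(K_0\) be an algebraic closure of its
fraction field.

After shrinking, the irreducible components \(D_\alpha\) of \(D\) are smooth over \(R\), and there are
\(v_\alpha\in\bbZ^d\) such that
\(\operatorname{div}(x^\nu)=\sum_\alpha\ip{\nu}{v_\alpha}D_\alpha\) for \(\nu\in\bbZ^d\), on every fibre.
Each \(v_\alpha\) is nonzero because \(X\) is closed in the torus. An \emph{alcove} is a connected
component of
\[
 \{s\in\bbR^d:\ip{s}{v_\alpha}\notin\bbZ\text{ for all }\alpha\}.
\]
Only finitely many alcoves meet \([0,1]^d\). Until \S\ref{sec:proofs} we fix one of them, \(\fa\), and put
\[
 m_\alpha=\lfloor\ip{s}{v_\alpha}\rfloor\quad(s\in\fa),\qquad
 E_0=\sum_\alpha m_\alpha D_\alpha,\qquad L=\cO(E_0).
\]

\subsection{Twisted de Rham complexes}

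For an \(R\)-algebra \(A\), a vector \(\sigma\in A^d\) and a divisor \(E=\sum e_\alpha D_\alpha\), put
\[
 \cK_E(\sigma)=\bigl(\Omega^\bullet_{\bar X_A/A}(\log D)\otimes\cO(E),\nabla_\sigma\bigr),
 \qquad \nabla_\sigma=d+\sum_i\sigma_i\dlog x_i\wedge{}.
\]
The residue along \(D_\alpha\) is \(\ip{\sigma}{v_\alpha}-e_\alpha\). We write
\(\cK(\sigma)=\cK_{E_0}(\sigma)\) and \(H(\sigma)=H^n(\bar X_A,\cK(\sigma))\). We shall use three facts.

\begin{enumerate}[label=\textup{(H\arabic*)},ref=\textup{(H\arabic*)}]
\item\label{H1} \emph{Hodge filtration.} In characteristic zero,
\(H^q(\bar X,\Omega^i(\log D)\otimes L)=0\) for \(i+q\ne n\). Indeed, take a rational \(s\in\fa\). The
residues of \(\nabla_s\) lie in \((0,1)\), so \(\cK(s)\) computes both the ordinary and the compactly
supported cohomology of a local system on the affine variety \(X\). This cohomology is concentrated
in degree \(n\), and the Hodge spectral sequence degenerates \cite[3.2]{EV}.

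After shrinking, the vanishing holds over \(R\), and the modules
\(V^i=H^{n-i}(\bar X,\Omega^i(\log D)\otimes L)\) are free and commute with base change. For every
\(\sigma\), the complex \(\cK(\sigma)\) then has hypercohomology only in degree \(n\). The module
\(H(\sigma)\) is free, commutes with base change, and has a Hodge filtration \(F^\bullet\) with graded
pieces \(V^i\otimes A\). Let \(b\) be its rank.

\item\label{H2} \emph{Contiguity.} The inclusion \(\cK_{E-D_\alpha}(\sigma)\subset\cK_E(\sigma)\) is a
quasi-isomorphism if \(\ip{\sigma}{v_\alpha}-e_\alpha\) is invertible, since this residue acts on the
quotient by a locally null-homotopic map \cite[2.10]{EV}. Multiplication by \(x^\nu\) identifies
\(\cK(\sigma+\nu)\) with \(\cK_{E_0-\operatorname{div}x^\nu}(\sigma)\). It therefore induces an isomorphism
\[
 T^\nu(\sigma)\colon H(\sigma+\nu)\xrightarrow{\ \sim\ }H(\sigma)
\]
provided that \(\ip{\sigma}{v_\alpha}-e\) is invertible for every \(\alpha\) and every integer \(e\) with
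\begin{equation}\label{eq:window}
 \min(m_\alpha,m_\alpha-\ip{\nu}{v_\alpha})<e\le\max(m_\alpha,m_\alpha-\ip{\nu}{v_\alpha}).
\end{equation}
If it is invertible for all integers \(e\), then \(H(\sigma)=H^n(X_A,\nabla_\sigma)\).

\item\label{H3} \emph{Conjugate filtration.} Let \(R\to\bbF_p\) be given, and let
\(\mu\in\bbZ^d\cap(p-1)\fa\). Over \(\bbF_p\), multiplication by \(x^{-\mu}\) identifies \(\cK(-\mu)\) with
\(\cK_{E_\mu}(0)\), where \(E_\mu=E_0+\operatorname{div}x^\mu\). The coefficient of \(D_\alpha\) in
\(E_\mu\) lies strictly between \(pm_\alpha\) and \(pm_\alpha+p\). By \ref{H2}, the inclusion
\(\cK_{pE_0}(0)\subset\cK_{E_\mu}(0)\) is a quasi-isomorphism. Hence
\[
 H(-\mu)\simeq\bH:=H^n(\bar X_p,\cK_{pE_0}(0)).
\]
The Cartier isomorphism identifies the \(i\)-th cohomology sheaf of \(\cK_{pE_0}(0)\) with
\(\Omega^i(\log D)\otimes L\). By \ref{H1}, the groups \(C_i=H^n(\tau_{\le i}\cK_{pE_0}(0))\) form an
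increasing filtration of \(\bH\), with \(C_i/C_{i-1}\simeq V^i\otimes\bbF_p\).

If \(\mu-\nu\) also lies in \((p-1)\fa\), then \(T^\nu(-\mu)\) is defined and corresponds to the
identity of \(\bH\). In particular it preserves the conjugate filtration \(C_\bullet\).
\end{enumerate}

\subsection{Frobenius}

We assume \(b>0\) from now on, the case \(b=0\) being covered by the trace formula below, with
\(\min\varnothing=\infty\). Let \(i_0\) be the least \(i\) with \(V^i\ne0\), and put \(V=V^{i_0}\). Write
\[
 \pr_\sigma\colon H(\sigma)\twoheadrightarrow V\otimes A,
 \qquad
 \iota\colon V\otimes\bbF_p\simeq C_{i_0}\hookrightarrow\bH
\]
for the projection to the first Hodge quotient and for the inverse Cartier map. The map \(\iota\) does
not depend on \(\mu\).

\begin{lem}\label{lem:criterion}
Let \(p>n+1\), let \(R\to\bbF_p\) be given, and let \(\mu\in\bbZ^d\cap(p-1)\fa\). Then
\(L(X_p,\chi_\mu;Y)^{(-1)^{n+1}}\) is a polynomial of degree \(b\), and the following hold.
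\begin{enumerate}[\upshape(i)]
\item If \(C_{k-1}\cap F^k=0\) in \(H(-\mu)\) for \(1\le k\le n\), its Newton polygon is the Hodge polygon.
\item If \(\Tr(\pr_{-\mu}\circ\iota)\ne0\), then \(v_p(S_1(X_p,\chi_\mu))=i_0\).
\end{enumerate}
\end{lem}

\begin{proof}
Lift the point to \(R\to\bbZ_p\) and put \(s=\mu/(p-1)\in\bbZ_p^d\), so that \(s\equiv-\mu\) modulo \(p\).
The free \(\bbZ_p\)-module \(H(s)\) is the logarithmic crystalline cohomology of the Kummer crystal
\((L,\nabla_s)\). It carries a Frobenius \(\varphi\), given in terms of a local logarithmic lifting
\(\Phi\) by
\[
 a\longmapsto x^\mu\,(\Phi^*x/x^p)^s\,\Phi^*a .
\]
This preserves \(L\) because \(pm_\alpha-\ip{\mu}{v_\alpha}\le m_\alpha\). On \(i\)-forms it is divisible by
\(p^i\), and the quotient reduces to \(x^\mu\) times the inverse Cartier operator. As usual for
\(p>n+1\) (see \cite{Kato} and \cite[\S4]{Fal}), it follows that \(\varphi(F^i)\subseteq p^iH(s)\), and
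that \(p^{-i}\varphi\) induces modulo \(p\) a map \(F^i/F^{i+1}\to C_i\) lifting the isomorphism
\(V^i\otimes\bbF_p\simeq C_i/C_{i-1}\) of \ref{H3}.

The residues are rational and not integral, so \(H(s)\otimes\bbQ\) is the rigid cohomology of \(X_p\)
with coefficients in the Kummer isocrystal of \(\chi_\mu\) \cite{BC}. The same holds for \(-s\) and the
line bundle \(L^{-1}(-D)\). By Poincar\'e duality, \(H(s)\otimes\bbQ\) is therefore also the
compactly supported rigid cohomology. The trace formula \cite{ELS} gives
\[
 S_m(X_p,\chi_\mu)=(-1)^n\Tr(\varphi^m),\qquad
 L(X_p,\chi_\mu;Y)^{(-1)^{n+1}}=\det(1-Y\varphi).
\]

Choose a basis of \(H(s)\) adapted to \(F^\bullet\), and give each basis vector its Hodge weight \(i\).
The matrix of \(\varphi\) is \(U\cdot\operatorname{diag}(p^i)\), where \(U\) is invertible and its
columns of weight \(<k\) span \(C_{k-1}\) modulo \(p\). Thus the Newton polygon lies above the Hodge
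polygon and has the same end points. The condition \(C_{k-1}\cap F^k=0\) says that the principal minor
of \(U\) on the weights \(<k\) is a unit. The corresponding minor of \(\varphi\) then has smaller
valuation than all other principal minors of that size, so the two polygons share the corresponding
vertex. This proves (i). Finally \(p^{-i_0}\varphi\) reduces to \(\iota\circ\pr_{-\mu}\), which proves (ii).
\end{proof}

\section{The contiguity module in characteristic zero}\label{sec:zero}

\subsection{Admissible directions}

Call \(u\in\bbZ^d\) \emph{admissible} if all the integers \(w_\alpha=\ip{u}{v_\alpha}\) are nonzero, the
function \(g=x^u\) has only nondegenerate critical points on \(X_{K_0}\), and \(g(c)/g(c')\) is not a
root of unity for distinct critical points \(c,c'\). Positive multiples of an admissible vector are
admissible. The next lemma is the only use of \((*)\).

\begin{lem}\label{lem:admissible}
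Admissible vectors exist.
\end{lem}

\begin{proof}
The forms \(\dlog x_i\) generate \(\Omega^1_X\). The pairs \((x,\theta)\) such that
\(\sum\theta_i\dlog x_i\) vanishes at \(x\) therefore form a vector bundle \(Z\) over \(X_{K_0}\), which
is irreducible of dimension \(d\). Choose a dense open subset of the \(\theta\)-space over which \(Z\) is
finite \'etale and all \(\ip{\theta}{v_\alpha}\) are nonzero. Embed \(K_0\) in \(\bbC_2\). Over a small
ball of \(\bbZ_2^d\) inside this open set, the points of \(Z\) are given by analytic functions
\(c(\theta)\). For two distinct ones, put
\[
 f(\theta)=\sum_i\theta_i\log_2\frac{x_i(c(\theta))}{x_i(c'(\theta))},
\]
where \(\log_2\) is the \(2\)-adic logarithm. As \(c\) and \(c'\) are critical points,
\(\partial f/\partial\theta_i=\log_2(x_i(c)/x_i(c'))\).

Suppose that \(f\) vanishes on a nonempty open subset of the ball. Then \(c'(\theta)=a\,c(\theta)\) on a
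smaller one, for a constant element \(a\ne1\) of the torus. The corresponding points
\((c(\theta),\theta)\) are Zariski dense in \(Z\), so the points \(c(\theta)\) are Zariski dense in \(X\).
Hence \(aX=X\), contrary to \((*)\). The zero set of each \(f\) is therefore closed and nowhere dense.
Any \(u\in\bbZ^d\) in the ball and outside these sets is admissible, since
\(f(u)=\log_2(g(c)/g(c'))\).
\end{proof}

\subsection{A vector bundle on the projective line}\label{sec:bundle}

Fix an admissible \(u\). Let \(\sigma=(\sigma_1,\dots,\sigma_d)\) be indeterminates, choose a linear
form \(t=t(\sigma)\) with rational coefficients such that \(t(u)=1\), and write \(\sigma=\sigma'+tu\).
Let \(K\) be an algebraic closure of \(K_0(\sigma')\). The \(K(t)\)-vector space \(H=H(\sigma)\) is a
difference module for the shift \(t\mapsto t+1\), with operator
\[
 (Ta)(t)=T^u(\sigma'+tu)\,a(t+1).
\]
Thus \(T\) is the shift followed by multiplication by \(g\).

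Let \(\cK\) be the complex on \(\bar X\times\bbP^1_K\) with terms
\((\Omega^i(\log D)\otimes L)\boxtimes\cO(i\infty)\) and differential \(\nabla_{\sigma'+tu}\). Near
\(\infty\), put \(\hbar=1/t\) and trivialize \(\cO(i\infty)\) by \(t^i\). The differential becomes
\(\hbar\nabla_{\sigma'}+\dlog g\wedge{}\). By \ref{H1}, the \(n\)-th direct image of \(\cK\) is a vector
bundle \(\cH\) on \(\bbP^1_K\) with generic fibre \(H\), and its Hodge filtration has graded pieces
\(V^i\otimes\cO(i)\). The Hodge filtration is therefore the Harder--Narasimhan filtration of \(\cH\).

The logarithmic form \(\dlog g\) has no zero on \(D\), because its residues \(w_\alpha\) are nonzero. The
fibre of \(\cK\) at \(\infty\) is its Koszul complex. Hence the fibre of \(\cH\) is a sum of lines
indexed by the critical points of \(g\),
\[
 \cH_\infty=\bigoplus_cK e_c .
\]
It inherits a filtration \(F^\bullet_\infty\). The rescaled residues are units near \(\infty\), so \(T\)
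extends there by \ref{H2}. It acts on \(\cH_\infty\) by \(\gamma=\operatorname{diag}(g(c))\).

\begin{lem}\label{lem:simple}
\begin{enumerate}[\upshape(i)]
\item The difference module \(H\) is simple.
\item For every \(m\), each \(T\)-invariant element of \(\End(H)^{\otimes m}\) is a global section of
\(\mathcal End(\cH)^{\otimes m}\).
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Formal structure at \(\infty\).} Modulo any power of \(\hbar\), the cohomology sheaves of \(\cK\)
are supported at the critical points. The completion of \(\cH\) at \(\infty\) is thus a sum of free
\(K[[\hbar]]\)-modules \(\hat\cH_c\) of rank one, each computed on the formal neighbourhood of \(c\).
There, choose coordinates with \(g=g(c)\exp(\sum z_i^2)\), and multiply by the formal function
\((x/x(c))^{\sigma'}\). The complex becomes independent of \(c\), and \(T\) becomes \(g(c)\) times an
operator independent of \(c\). So there are generators \(\hat e_c\) and a single unit
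\(\beta\in K[[\hbar]]\) with
\[
 T\hat e_c=g(c)\,\beta\,\hat e_c .
\]
For a constant \(\lambda\), the equation \(\lambda f(t+1)=f(t)\) has no nonzero solution in
\(K((\hbar))\) unless \(\lambda=1\), and then its solutions are the constants. It follows that the
modules \(\hat H_c=\hat\cH_c[1/\hbar]\) are pairwise non-isomorphic. It also follows that invariant
elements of \(\End(H)^{\otimes m}\), on which \(\beta\) cancels, are regular at \(\infty\).

(i) Let \(W\subseteq H\) be a submodule. Its completion is a sum of some of the \(\hat H_c\), and \(W\)
is the intersection of \(H\) with that sum. Let \(\nu\in\bbZ^d\), and take any automorphism of \(K(t)\)
which preserves \(K\), fixes \(K_0\), and sends \(\sigma\) to \(\sigma+\nu\). Followed by multiplication by
\(x^\nu\), it acts semilinearly on \(H\) and on its completion. It preserves each \(\hat H_c\), since
\(c\) is defined over \(K_0\). Hence it preserves \(W\). Taking \(\nu=0\), we see that \(W\) descends to a
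subspace of \(H^n(X_{K_0(\sigma)},\nabla_\sigma)\). Taking all \(\nu\), we see that this subspace is
stable under all the shifts.

With its shifts, \(H^n(X_{K_0(\sigma)},\nabla_\sigma)\) is the Mellin transform of the direct image of
\(\cO_X\) under \(X\hookrightarrow\Gm^d\) as a \(\mathcal D\)-module \cite{LS}. That is, it is obtained
from the global sections of this \(\mathcal D\)-module by inverting the nonzero polynomials in the
operators \(x_i\partial_i\). The \(\mathcal D\)-module is simple by Kashiwara's equivalence, as \(X\) is
smooth, connected and closed. So \(W=0\) or \(W=H\).

(ii) It remains to treat the finite points. Fix \(s\in\fa\). For \(t_0\in K\), put
\(y_\alpha(t_0)=t_0+\ip{\sigma'}{v_\alpha}/w_\alpha\). By \eqref{eq:window}, the map
\(T^u(\sigma'+t_0u)\) is defined and invertible unless, for some \(\alpha\),
\begin{equation}\label{eq:cross}
 w_\alpha y_\alpha(t_0)\in\bbZ
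 \qquad\text{and}\qquad
 y_\alpha(t_0)<\ip{s}{v_\alpha}/w_\alpha<y_\alpha(t_0)+1 .
\end{equation}
Suppose that \eqref{eq:cross} holds for \((t_0,\alpha)\) and for \((t_0+j,\alpha')\), with \(j\in\bbZ\).
The vector \(v_\alpha/w_\alpha-v_{\alpha'}/w_{\alpha'}\) is orthogonal to \(u\) and has rational pairing
with the generic point \(\sigma'\) of the hyperplane \(t=0\). It is therefore zero, and the
inequalities force \(j=0\). Thus \(T\) is an isomorphism at all but at most one point of each
\(\bbZ\)-orbit. An invariant section with a pole at \(t_0\) would have a pole at every \(t_0+j\) with
\(j\ge0\), or at every \(t_0-j\) with \(j\ge0\). This is impossible.
\end{proof}

\subsection{The summand generated by a Hodge line}

Fix \(k\) such that the rank \(r\) of \(F^k\) satisfies \(0<r<b\). Let \(\ell\) be a generator of
\(\bigwedge^rF^k\) over \(R[\sigma]\), and let \(N\subseteq\bigwedge^rH\) be the span of the
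\(T^j\ell\) for \(j\ge0\). It is a submodule, with basis the \(T^j\ell\) for \(0\le j<\dim N\). For a set
\(J\) of \(r\) critical points, put \(e_J=\bigwedge_{c\in J}e_c\). Endomorphisms of \(H\) act on
\(\bigwedge^rH\) as derivations.

\begin{prop}\label{prop:projector}
There exist
\begin{itemize}
\item an idempotent endomorphism \(\pi\) of the bundle \(\bigwedge^r\cH\), commuting with \(T\), with
generic image \(N\),
\item a diagonal endomorphism \(h\) of \(\cH_\infty\), with entries \(h(c)\in\{0,\dots,n\}\),
\item an endomorphism \(y\) of \(H\), regular at \(\infty\), with \(y(\infty)=h\) and \([y,\pi]=0\),
\end{itemize}
such that the set \(J=\{c:h(c)\ge k\}\) has the following properties. The projection
\(F^k_\infty\to\bigoplus_{c\in J}Ke_c\) is an isomorphism, and \(\pi(\infty)e_J=e_J\).
\end{prop}

\begin{proof}
Difference modules over \(K(t)\) form a neutral tannakian category over \(K\) \cite[\S1.4]{vdPS}. As
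\(H\) is simple and \(K\) has characteristic zero, all tensor constructions on \(H\) are semisimple. Let
\(\cT\) be the tannakian subcategory generated by \(\End(H)\). Its objects are summands of sums of
tensor powers of \(\End(H)\). By Lemma~\ref{lem:simple}(ii), the assignment
\(\End(H)\mapsto\mathcal End(\cH)\) extends to a tensor functor from \(\cT\) to vector bundles on
\(\bbP^1_K\). This functor is exact because \(\cT\) is semisimple.

The fibre at \(\infty\) is then a fibre functor on \(\cT\). Its automorphism group is reductive and acts
faithfully on \(\End(\cH_\infty)\) by algebra automorphisms. Let
\(G\subseteq\operatorname{GL}(\cH_\infty)\) be its inverse image. The operator \(T\) gives a tensor
automorphism of the fibre functor, so \(\gamma\in G\). Some power of \(\gamma\) lies in a maximal torus
\(S\) of \(G^\circ\). This power has distinct eigenvalues, since \(u\) is admissible, so \(S\) is diagonal
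in the basis \((e_c)\).

The Harder--Narasimhan filtration on \(\bbP^1\) is functorial and compatible with direct sums and tensor
products. It defines an exact tensor filtration of the fibre functor. In characteristic zero such a
filtration is split by a cocharacter \cite[IV.2.4]{Saa}. Consequently \(F^\bullet_\infty\) is split by
a cocharacter of \(G\), and its stabilizer \(P\) in \(G^\circ\) is parabolic.

By Borel's fixed point theorem, the closure of the \(S\)-orbit of \(F^\bullet_\infty\) in \(G^\circ/P\)
contains an \(S\)-fixed flag \(F'=g_0F^\bullet_\infty\), with \(g_0\in G^\circ\). This flag is split by a
cocharacter of its stabilizer. After conjugating inside the stabilizer, we may take it to be a
cocharacter of \(S\). Let \(h\in\operatorname{Lie}G\) be its derivative. Then
\(F'^k=\bigoplus_{c\in J}Ke_c\). The Pl\"ucker coordinate indexed by \(J\) is an eigenvector for \(S\)
and does not vanish at \(F'^k\). It therefore does not vanish at \(F^k_\infty\), which gives the
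assertion on the projection.

Choose a projector \(\pi\) of \(\bigwedge^rH\) onto \(N\) that commutes with \(T\). It is an invariant
element of the object \(\End(\bigwedge^rH)\) of \(\cT\). So it extends over \(\bbP^1\), and
\(\pi(\infty)\) commutes with \(G\). Since \(\pi\ell=\ell\), the map \(\pi(\infty)\) fixes the line
\(\bigwedge^rF^k_\infty\) pointwise. It therefore fixes \(e_J\), which spans the translate of this line
by \(g_0\).

Finally, \(y\mapsto[y,\pi]\) is a morphism \(\End(H)\to\End(\bigwedge^rH)\) in \(\cT\). By exactness, the
fibre at \(\infty\) of its kernel is the commutant of \(\pi(\infty)\), which contains \(h\). Take for
\(y\) a local section of the kernel through \(h\).
\end{proof}

\section{Hasse invariants along arithmetic progressions}\label{sec:modp}

Put \(B=2^b+b^2\).

\begin{prop}\label{prop:progression}
Let \(u\) be admissible. There is a nonzero polynomial \(Q\in R[\sigma]\) with the following property.
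Let \(R\to\bbF_p\) be a homomorphism. Let \(\mu\in\bbZ^d\) satisfy \(Q(-\mu)\ne0\) in \(\bbF_p\) and
\(\mu-ju\in(p-1)\fa\) for \(0\le j<B\). Then:
\begin{enumerate}[\upshape(i)]
\item for each \(1\le k\le n\), there is \(0\le j<B\) with \(C_{k-1}\cap F^k=0\) in \(H(-\mu+ju)\),
\item there is \(0\le j<B\) with \(\Tr(\pr_{-\mu+ju}\circ\iota)\ne0\).
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to find one polynomial for each assertion and take the product.

\emph{Proof of \textup{(ii)}.} The difference module \(\Hom(H,V\otimes K(t))\) is a sum of copies of the
simple module \(H^\vee\), whose endomorphisms are the scalars in \(K\). The components of
\(\pr_\sigma\) are linearly independent, because \(\pr_\sigma\) is surjective. So no nonzero morphism to
\(H^\vee\) kills \(\pr_\sigma\), and \(\pr_\sigma\) generates the module. The elements
\[
 \pr_{\sigma+ju}\circ T^{ju}(\sigma)^{-1}\qquad(0\le j<b\cdot\operatorname{rank}V)
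\]
therefore form a basis. They are defined, and remain a basis, wherever a certain nonzero polynomial
\(Q\) is invertible. The linear form \(f\mapsto\Tr(f\circ\iota)\) on \(\Hom(\bH,V\otimes\bbF_p)\) is
nonzero, as \(\iota\) is injective. It is therefore nonzero on one of these basis elements at
\(\sigma=-\mu\). By \ref{H3}, this is (ii).

\emph{Proof of \textup{(i)}.} There is nothing to prove if the rank \(r\) of \(F^k\) is \(0\) or \(b\).
Otherwise, take \(\pi\), \(h\), \(y\) and \(J\) from Proposition~\ref{prop:projector}.

\emph{Step 1. Spreading out.} Choose a finitely generated \(R[\sigma']\)-subalgebra \(A\subset K\) in
which \((nb)!\), the \(w_\alpha\) and the denominators of \(t\) are invertible, and over which the
following hold. The zero scheme of \(\dlog g\) is the disjoint union of the sections \(c\). The
differences \(g(c)-g(c')\) are units for \(c\ne c'\). The basis \((e_c)\) and the maps \(\pi\), \(y\) are
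defined, \(y\) being regular along the section \(\infty\), and all the conclusions of
Proposition~\ref{prop:projector} at \(\infty\), and its commutation relations, remain valid.

For some nonzero \(Q_1\in A[t]\), the \(T^j\ell\) with \(0\le j<\dim N\) form a basis of the image of
\(\pi\) over \(A[t,1/Q_1]\). The morphism \(\Spec A[t,1/Q_1]\to\Spec R[\sigma]\) is dominant and of finite
type. Choose \(Q\ne0\) such that its image contains the locus \(Q\ne0\).

Now let \(R\to\bbF_p\) and \(\mu\) be as in the statement, and put \(\kappa=\bar\bbF_p\). The point
\(\sigma=-\mu\) lifts to a homomorphism \(A\to\kappa\) together with a value \(t_0\) of \(t\). Here
\(\sigma'\in\bbF_p^d\), \(t_0\in\bbF_p\) and \(\sigma'+t_0u=-\mu\). For the rest of the proof we work over
\(\kappa\), and keep the notation \(\cK\), \(\cH\), \(H\), \(T\), \(\pi\), \(y\), \(h\) for the specializations.

\emph{Step 2. Splitting by critical points.} For a local logarithmic vector field \(\xi\), let
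\(\mathcal L_\xi\) be the Lie derivative on \(\cK\), which is null-homotopic by Cartan's formula. The
operator \(\mathcal L_\xi^p-\mathcal L_{\xi^p}\) is multiplication by the \(p\)-curvature (compare
\cite{Ogus}), which here is
\[
 (t^p-t)\,\ip{\xi}{\dlog g}^p .
\]
Over \(\kappa(t)\), the cohomology sheaves of \(\cK\) are therefore supported at the critical points of
\(g\). This gives a decomposition
\begin{equation}\label{eq:split}
 H=\bigoplus_cH_c .
\end{equation}
The operator \(\Psi=T^p\) is \(\kappa(t)\)-linear, and is induced by multiplication by \(g^p\). Hence
\(\Psi-g(c)^p\) is nilpotent on \(H_c\). On the other hand \(\Psi\) is regular at \(\infty\), with value
\(\gamma^p\), whose eigenvalues \(g(c)^p\) are simple. So each \(H_c\) is a line. The projector onto it is
a polynomial in \(\Psi\) with constant coefficients, and specializes at \(\infty\) to the projector onto
\(\kappa e_c\). We use \eqref{eq:split} to identify the diagonal endomorphisms of \(H\) with
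\(\kappa(t)^b\).

\emph{Step 3. The projector commutes with \(h\).} Let \(\mathfrak g\subseteq\End(H)\) be the space of
endomorphisms whose action on \(\bigwedge^rH\) commutes with \(\pi\). It is stable under \(p\)-th powers,
because the action is the derivative of a representation of \(\operatorname{GL}(H)\). It is stable
under conjugation by \(\Psi\), because \(\pi\) commutes with \(T\). As \(\Psi\) has distinct eigenvalues,
\(\mathfrak g\) contains the diagonal part \(y_0\) of \(y\). This element is regular at \(\infty\), with
value \(h\).

Let \(\mathfrak d\subseteq\kappa(t)^b\) be the space of diagonal elements of \(\mathfrak g\). It is stable
under the coordinatewise \(p\)-th power. Each vector of its reduced echelon basis has the same pivot
entries as its \(p\)-th power, so equals it. Hence \(\mathfrak d\) is cut out by linear equations with
coefficients in \(\bbF_p\). These are satisfied by \(y_0\), and so by \(y_0(\infty)=h\). Thus the
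\emph{constant} diagonal endomorphism \(h\) lies in \(\mathfrak g\).

Put \(H_I=\bigotimes_{c\in I}H_c\subseteq\bigwedge^rH\) for each set \(I\) of \(r\) critical points. Then
\(h\) acts on \(H_I\) by \(\sum_{c\in I}h(c)\). For \(I\ne J\), this integer is smaller than
\(\sum_{c\in J}h(c)\) by an amount between \(1\) and \(nr\), which is nonzero modulo \(p\). So \(\pi\)
preserves both \(H_J\) and \(\bigoplus_{I\ne J}H_I\). It acts on the line \(H_J\) by \(0\) or \(1\), and
\(\pi(\infty)e_J=e_J\) shows that it acts by \(1\). Let \(\phi\) be a nonzero linear form on
\(\bigwedge^rH\) vanishing on \(H_I\) for all \(I\ne J\). We have proved that
\begin{equation}\label{eq:fixed}
 \phi\circ\pi=\phi .
\end{equation}

\emph{Step 4. Specialization at \(t_0\).} Scale \(\phi\) to be regular and nonzero at \(t_0\). Up to a
scalar, it is the \(r\)-th exterior power of the projection of \(H\) onto its quotient by
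\(\bigoplus_{c\notin J}H_c\). By Lemma~\ref{lem:limit}, the limit of this subspace at \(t_0\) is
\(C_{k-1}\). So \(\phi(t_0)\) is a nonzero multiple of the \(r\)-th exterior power of
\(H(-\mu)\to H(-\mu)/C_{k-1}\), with scalars extended to \(\kappa\).

By \eqref{eq:fixed}, the form \(\phi(t_0)\) does not vanish on the image of \(\pi(t_0)\). By Step~1, it is
nonzero on \((T^j\ell)(t_0)\) for some \(0\le j<B\). This means that the image under \(T^{ju}(-\mu)\) of
\(F^kH(-\mu+ju)\) is complementary to \(C_{k-1}\). As \(T^{ju}(-\mu)\) preserves the conjugate filtration
by \ref{H3}, assertion (i) follows.
\end{proof}

\section{Proofs of Theorems~\ref{thm:newton} and~\ref{thm:sum} and Corollary~\ref{cor:dirichlet}}
\label{sec:proofs}

\begin{proof}[Proof of Theorems~\ref{thm:newton} and~\ref{thm:sum}]
Put \(\eta=\varepsilon/(2n+2)\). By Szemer\'edi's theorem \cite{Sz}, there is an integer \(M\) such that
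every subset of \(\{0,\dots,M-1\}\) with at least \(\eta M\) elements contains an arithmetic progression
of length \(B\). Choose an admissible \(u\) by Lemma~\ref{lem:admissible}. Apply
Proposition~\ref{prop:progression} to \(u,2u,\dots,Mu\) and to each alcove meeting \([0,1]^d\), and let
\(Q\) be the product of the resulting polynomials. Shrink \(R\) so that one coefficient of \(Q\) is a
unit. The reduction of \(Q\) under any homomorphism \(R\to\bbF_p\) is then nonzero, and has
\(O(p^{d-1})\) zeros in \(\bbF_p^d\). Here and below the implied constants are independent of \(p\) and of
the homomorphism.

Partition \(\bbZ^d\) into strings \(\{\mu-ju:0\le j<M\}\). Call a string \emph{good} if it lies in
\((p-1)\fa\) for one of our alcoves \(\fa\), and \(Q(-\mu')\ne0\) in \(\bbF_p\) at each of its points
\(\mu'\). Consider a point of \(\{0,\dots,p-2\}^d\) whose string is not good. It lies within bounded
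distance of one of boundedly many hyperplanes \(\ip{\mu}{v_\alpha}\in(p-1)\bbZ\), or of a point \(\mu'\)
with \(Q(-\mu')=0\) in \(\bbF_p\). There are \(O(p^{d-1})\) such points.

Lemma~\ref{lem:criterion} involves \(n+1\) conditions on \(\mu\), one for each \(k\) and one on the trace.
Suppose that one of them fails at \(\eta M\) or more points of a good string. It then fails along a
progression of length \(B\) with difference \(-\delta u\), where \(1\le\delta\le M\). This contradicts
Proposition~\ref{prop:progression} for \(\delta u\). So all the conditions hold at all but at most
\((n+1)\eta M\) points of each good string. At most \((p+O(1))^d/M\) strings meet
\(\{0,\dots,p-2\}^d\). The number of characters to which Lemma~\ref{lem:criterion} does not apply is
therefore at most
\[
 (n+1)\eta\,p^d+O(p^{d-1}),
\]
which is less than \(\varepsilon p^d\) for large \(p\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dirichlet}]
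Take \(R=\bbZ[\lambda_1,\dots,\lambda_d][\prod_{i<j}(\lambda_i-\lambda_j)^{-1}]\), and embed
\(X=\bbP^1\setminus\{\lambda_1,\dots,\lambda_d,\infty\}\) by \(x_i=z-\lambda_i\). A translation preserving a
fibre of \(X\) induces an automorphism of \(\bbP^1\) fixing the \(d+1\ge3\) punctures, so \((*)\) holds. Up
to the sign of \(Y\), the function \(L(X_p,\chi_\mu;Y)\) is the Dirichlet \(L\)-function in the statement.
For \(s\in(0,1)^d\) with non-integral sum, put \(r=\lfloor\sum s_i\rfloor\). Then \(L_s\simeq\cO(-r-1)\)
and \(\Omega^1(\log D)\simeq\cO(d-1)\), so \(h^0(s)=r\) and \(h^1(s)=d-1-r\). Apply
Theorem~\ref{thm:newton}.
\end{proof}

\appendix

\section{The conjugate filtration as a limit}

We keep the notation of Steps~1 and~2 in the proof of Proposition~\ref{prop:progression}. Put
\(z=t-t_0\), and let \(\cO_0\) be the local ring of \(\bbP^1_\kappa\) at \(t_0\). Over \(\cO_0\), the
differential of \(\cK\) is \(\nabla=\nabla_{-\mu}+z\dlog g\wedge{}\). We regard \(\cK\) as a complex of
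coherent sheaves without \(z\)-torsion on \(\bar X'\times\Spec\cO_0\), where \(\bar X'\) is the Frobenius
twist of \(\bar X_\kappa\). Put \(M=H^n(\cK)\). This is a lattice in \(H\), with
\(M/zM=H(-\mu)\otimes\kappa\). The \emph{limit} at \(t_0\) of a subspace \(W\subseteq H\) is the image of
\(W\cap M\) in \(M/zM\). It has the same dimension as \(W\).

\begin{lem}\label{lem:limit}
Let \(1\le k\le n\), and let \(J\) be a set of critical points such that the projection
\(F^k_\infty\to\bigoplus_{c\in J}\kappa e_c\) is an isomorphism. Then the limit at \(t_0\) of
\(\bigoplus_{c\notin J}H_c\) is \(C_{k-1}\otimes\kappa\).
\end{lem}

\begin{proof}
Let \(\bar\cK=\cK/z\cK\), with cocycles \(\mathcal Z^i\), coboundaries \(\mathcal B^i\) and cohomology
sheaves \(\mathcal E^i\). The Bockstein map \(\mathcal E^i\to\mathcal E^{i+1}\) is the wedge product with
\(\dlog g\). By the Cartier isomorphism of \ref{H3}, the complex \(\mathcal E^\bullet\) is therefore the
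Frobenius twist of the Koszul complex that computes \(\cH_\infty\). In particular, by \ref{H1}, the
complexes \(\mathcal E^{\ge j}\) have hypercohomology only in degree \(n\), where it is the Frobenius
twist of \(F^j_\infty\).

For \(j\ge0\), define a subcomplex \(\cK_j\subseteq\cK\) by
\[
 \cK_j^i=z^j\cK^i\quad(i<j),\qquad
 \cK_j^i=\{a\in z^i\cK^i:\nabla a\in z^{i+1}\cK^{i+1}\}\quad(i\ge j),
\]
and put \(\cK_{-1}=\cK_0\). Then \(\cK_n=z^n\cK\), and division by \(z^j\) gives an isomorphism
\begin{equation}\label{eq:conj}
 \cK_j/\cK_{j+1}\simeq\tau_{\le j}\bar\cK .
\end{equation}
By \ref{H1}, \ref{H3} and descending induction, each \(\cK_j\) has hypercohomology only in degree \(n\).
Division by \(z^i\) in degree \(i\) gives a surjection of complexes
\begin{equation}\label{eq:hodge}
 \cK_j/z\cK_{j-1}\longrightarrow\mathcal E^{\ge j}.
\end{equation}
Its kernel is \(\bar\cK^{j-1}/\mathcal Z^{j-1}\simeq\mathcal B^j\) in degree \(j-1\). In degree \(i\ge j\), it
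is an extension of \(\mathcal B^i\) by \(\bar\cK^i/\mathcal Z^i\simeq\mathcal B^{i+1}\). The differential
maps the subsheaf \(\mathcal B^{i+1}\) in degree \(i\) isomorphically onto the quotient
\(\mathcal B^{i+1}\) in degree \(i+1\). So the kernel is acyclic, and \eqref{eq:hodge} is a
quasi-isomorphism.

Put \(M'=H^n(\cK_0)\). By \eqref{eq:hodge} for \(j=0\), this is a lattice in \(H\), and \(M'/zM'\) is the
Frobenius twist of \(\cH_\infty\). Away from the critical points, \(\cK_0\) is acyclic both modulo \(z\)
and after inverting \(z\), hence is acyclic. Therefore \(M'=\bigoplus_cM'_c\), where \(M'_c\) is a lattice
in \(H_c\) reducing to the twist of \(\kappa e_c\). Put \(W=\bigoplus_{c\notin J}M'_c\).

By \eqref{eq:hodge} for \(j=k\), the image of \(H^n(\cK_k)\) in \(M'/zM'\) is the twist of \(F^k_\infty\).
By hypothesis it is complementary to \(W/zW\). Nakayama's lemma and the inclusion
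\(\cK_k\subseteq z^k\cK\) give
\[
 M'=W+\operatorname{im}H^n(\cK_k)\subseteq W+z^kM .
\]
By \eqref{eq:conj} for \(j=k-1\), every element of \(C_{k-1}\otimes\kappa\) is the reduction of
\(z^{1-k}a\), for some \(a\) in the image of \(H^n(\cK_{k-1})\). This image lies in \(M'\), so
\(a=w+z^km\) with \(w\in W\) and \(m\in M\). Then \(z^{1-k}w\) lies in \(M\) and has the same reduction as
\(z^{1-k}a\). Hence \(C_{k-1}\otimes\kappa\) is contained in the limit of \(\bigoplus_{c\notin J}H_c\). Both
spaces have dimension \(b-\#J\), so they are equal.
\end{proof}

\begin{thebibliography}{FFK21}

\bibitem[AS11]{AS} A.~Adolphson and S.~Sperber, \emph{\(p\)-adic estimates for multiplicative character
sums}, arXiv:1103.5513.

\bibitem[BC94]{BC} F.~Baldassarri and B.~Chiarellotto, \emph{Algebraic versus rigid cohomology with
logarithmic coefficients}, Barsotti Symposium in Algebraic Geometry, Academic Press, 1994.

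\bibitem[BO78]{BO} P.~Berthelot and A.~Ogus, \emph{Notes on crystalline cohomology}, Princeton
University Press, 1978.

\bibitem[B\'ez89]{Bez} J.-P.~B\'ezivin, \emph{Une g\'en\'eralisation du th\'eor\`eme de
Skolem--Mahler--Lech}, Quart. J. Math. Oxford \textbf{40} (1989).

\bibitem[Bou01]{Bouw} I.~Bouw, \emph{The \(p\)-rank of ramified covers of curves}, Compositio Math.
\textbf{126} (2001).

\bibitem[EV92]{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20,
Birkh\"auser, 1992.

\bibitem[\'ELS93]{ELS} J.-Y.~\'Etesse and B.~Le~Stum, \emph{Fonctions \(L\) associ\'ees aux
\(F\)-isocristaux surconvergents I}, Math. Ann. \textbf{296} (1993).

\bibitem[Fal89]{Fal} G.~Faltings, \emph{Crystalline cohomology and \(p\)-adic Galois representations},
Algebraic analysis, geometry, and number theory, Johns Hopkins University Press, 1989.

\bibitem[FFK21]{FFK} A.~Forey, J.~Fres\'an and E.~Kowalski, \emph{Arithmetic Fourier transforms over
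finite fields: generic vanishing, convolution, and equidistribution}, arXiv:2109.11961.

\bibitem[Ill90]{Ill} L.~Illusie, \emph{Ordinarit\'e des intersections compl\`etes g\'en\'erales}, The
Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[Kat87]{Kato} K.~Kato, \emph{On \(p\)-adic vanishing cycles (application of ideas of
Fontaine--Messing)}, Adv. Stud. Pure Math. \textbf{10} (1987).

\bibitem[Kat12]{Katz12} N.~M.~Katz, \emph{Convolution and equidistribution}, Ann. of Math. Studies 180,
Princeton University Press, 2012.

\bibitem[Kr\"a22]{Kr} T.~Kr\"amer, \emph{Characteristic cycles and the microlocal geometry of the Gauss
map, I}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

\bibitem[KM20]{KM} J.~Kramer-Miller, \emph{\(p\)-adic estimates of abelian Artin \(L\)-functions on
curves}, arXiv:2006.04936.

\bibitem[LS91]{LS} F.~Loeser and C.~Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants
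d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. \textbf{66} (1991).

\bibitem[Maz73]{Mazur} B.~Mazur, \emph{Frobenius and the Hodge filtration (estimates)}, Ann. of Math.
\textbf{98} (1973).

\bibitem[MS11]{MS} M.~Musta\c{t}\u{a} and V.~Srinivas, \emph{Ordinary varieties and the comparison
between multiplier ideals and test ideals}, Nagoya Math. J. \textbf{204} (2011).

\bibitem[Ogu04]{Ogus} A.~Ogus, \emph{Higgs cohomology, \(p\)-curvature, and the Cartier isomorphism},
Compositio Math. \textbf{140} (2004).

\bibitem[vdPS97]{vdPS} M.~van der Put and M.~F.~Singer, \emph{Galois theory of difference equations},
Lecture Notes in Math. 1666, Springer, 1997.

\bibitem[Ray82]{Ray} M.~Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc.
Math. France \textbf{110} (1982).

\bibitem[Saa72]{Saa} N.~Saavedra Rivano, \emph{Cat\'egories tannakiennes}, Lecture Notes in Math. 265,
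Springer, 1972.

\bibitem[Saw16]{Sawin} W.~Sawin, \emph{Ordinary primes for abelian surfaces}, C. R. Math. Acad. Sci.
Paris \textbf{354} (2016).

\bibitem[Sti90]{St} L.~Stickelberger, \emph{Ueber eine Verallgemeinerung der Kreistheilung}, Math. Ann.
\textbf{37} (1890).

\bibitem[Sze75]{Sz} E.~Szemer\'edi, \emph{On sets of integers containing no \(k\) elements in arithmetic
progression}, Acta Arith. \textbf{27} (1975).

\bibitem[Tam03]{Tam} A.~Tamagawa, \emph{On the tame fundamental groups of curves over algebraically
closed fields of characteristic \(>0\)}, Galois groups and fundamental groups, MSRI Publ. 41, 2003.

\bibitem[VV24]{VV} A.~Varchenko and V.~Vologodsky, \emph{Finding all solutions to the KZ equations in
characteristic \(p\)}, arXiv:2405.05159.

\bibitem[Zhu26]{Zhu} H.~J.~Zhu, \emph{Construction of generically ordinary families of hyperelliptic
curves}, arXiv:2606.31783.

\end{thebibliography}

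\end{document}
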